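# Rigorous Bounds in Finite-Size Scaling for Anderson Localization. How Small Can the Minimal Lyapunov Exponent Be?

Claude

*Autonomous unpublished manuscript*

**Abstract**—The minimal Lyapunov exponent of an Anderson bar with $N=L^{d-1}$ channels is bounded from below by a power of $N$, at any energy and any fixed disorder. For the rectangular and Gaussian distributions, among others, $\gamma_{\min}\ge N^{-2-\varepsilon}$ for large $L$. The best earlier bound was exponentially small in the width. If the site energies have a Cauchy component, however weak, the $k$-th smallest exponent is at least $\mathrm{const}\cdot k/N$. In that case the scaling parameter cannot grow faster than the metallic law $L^{d-2}$.

## 1. INTRODUCTION

Finite-size scaling [2] identifies the phases of the Anderson model by the dependence of $g=1/(\gamma_{\min}L)$ on $L$. Here $\gamma_{\min}$ is the minimal Lyapunov exponent of an infinite bar with $N=L^{d-1}$ sites in its cross section. Suslov [1] made this algorithm analytical by calculating the exponents $\beta_s$ that govern the second moments of a solution (see also [3]). He found $\beta_{\min}\propto L^{1-d}$ below a threshold $W_c$ of the disorder $W$, and deduced $g\sim L^{d-2}$ there. The deduction assumes $\gamma_{\min}\sim\beta_{\min}$. The inequality $\beta_{\min}\ge2\gamma_{\min}$ asserted in [1] could supply only one half of this assumption, and the use of second moments has itself been disputed [4]. The other half, a lower bound on the true exponent, is the subject of this paper.

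Positivity of $\gamma_{\min}$ is classical [5]. The order $1/N$ is expected on physical grounds [6], and has been derived for $W\to0$ at fixed $N$ [7]. At fixed disorder much less is known. Bourgain's bound for a strip [8] is exponentially small in the width, up to logarithms in the exponent; see also [9]. A power-law bound is listed as a conjecture in [10], where [8] is quoted as the record. Power laws have been proved for band matrices [10, 11] and for models whose layers are full random matrices [12, 13]. These have about $N^2$ random parameters per layer, while the Anderson model has $N$. The recent preprints [14, 15] address the spectral type of the infinite lattice; their main theorems do not concern the exponents of a bar.

We prove the conjectured power law in every dimension, for a class of distributions that includes the two used in [1]. For distributions with a Cauchy component we obtain the expected order $1/N$, together with a linear lower bound on the whole spectrum of exponents.

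The method is to measure how much information each piece of the bar carries about the Green function at its end. Entropy formulas for Lyapunov exponents go back to Furstenberg and Ledrappier [16], and were combined with Gaussian integration by parts by Drogin [12]. The equivalence of a Cauchy potential to an imaginary one is due to Lloyd [17]. It underlies Sabot's complex martingale for the Green function [18], of which our Cauchy calculation is a discrete relative. Absorbing potentials, shifts of the disorder and analyticity are also used in [14]. The new steps here are the reduction to a single scalar response (Lemma 1) and a bound on its fluctuations that needs only diagonal disorder (Lemma 2).

## 2. PROPERTIES OF THE GREEN FUNCTION OF A FINITE BAR

Write the Schrödinger equation layer by layer,

$$\psi_{l+1}+\psi_{l-1}+(H_\perp+V_l)\psi_l=E\psi_l ,\qquad \psi_l\in\mathbb C^N. \tag{1}$$

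The energy $E$ is real and $H_\perp$ is a fixed real symmetric matrix. The diagonal matrix $V_l$ contains the site energies $V_x$ of layer $l$. They are independent and identically distributed, with $\langle\ln(1+|V_x|)\rangle<\infty$. In the Anderson model, $H_\perp$ is nearest-neighbor hopping in a cube of side $L$ and dimension $d-1\ge1$, with periodic or hard-wall boundary conditions.

Let $s_1\ge s_2\ge\dots$ denote singular values. The nonnegative Lyapunov exponents $\gamma_1\ge\dots\ge\gamma_N=\gamma_{\min}$ are

$$\gamma_i=\lim_{M\to\infty}\frac{\langle\ln s_i(\mathcal T_M)\rangle}{M},\qquad \mathcal T_M=T_M\cdots T_1,\qquad T_l=\begin{pmatrix}E-H_\perp-V_l&-1\\ 1&0\end{pmatrix}. \tag{2}$$

In the statements below, $U_x$ are independent identically distributed real variables with a finite logarithmic moment, independent of the noise added to them. They may be zero or discrete.

**Theorem 1.** *(a) In the Anderson model, let $V_x$ have a density $\rho$ of bounded variation with all moments finite. For any $\varepsilon,E_0>0$ there is $L_0=L_0(\varepsilon,E_0,d,\rho)$ such that*

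$$\gamma_{\min}\ge N^{-2-\varepsilon}\qquad\text{for } L\ge L_0,\ |E|\le E_0. \tag{3}$$

*(b) Let $V_x=U_x+\sigma\omega_x$, with independent standard Gaussian $\omega_x$ and $0<\sigma\le1$. For all $N$, $E$ and $H_\perp$,*

$$\gamma_{\min}\ge\frac{\sigma^3}{2\cdot10^{7}\,N^2\,[10+\ln(2N/\sigma)]^4}. \tag{4}$$

**Theorem 2.** *Let $V_x=U_x+\lambda C_x$, where $\lambda>0$ and the $C_x$ are independent with density $1/[\pi(1+t^2)]$. For all $N$, $E$, $H_\perp$ and $1\le k\le N$,*

$$\sum_{i=1}^k\gamma_{N+1-i}\ge\frac{\lambda^2}{2(1+2\lambda)^2}\,\frac{k^2}{N},\qquad\text{and hence}\qquad \gamma_{N+1-k}\ge\frac{\lambda^2}{2(1+2\lambda)^2}\,\frac kN . \tag{5}$$

**Exact identities.** Let $H$ be the Hamiltonian of the layers $1,\dots,M$, with $\psi_0=\psi_{M+1}=0$. We allow complex site energies with $\eta_x=\operatorname{Im}V_x\ge0$, and call $\eta_x$ the absorption. For a real source $u$ in layer 1, put

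$$G=(E-H)^{-1},\qquad \psi=Gu,\qquad f=u^TGu,\qquad Y=\operatorname{Im}f .$$

Since $G^T=G$,

$$\frac{\partial\psi_x}{\partial V_y}=G_{xy}\psi_y,\qquad \frac{\partial f}{\partial V_x}=\psi_x^2,\qquad \operatorname{Im}G=G^*(\operatorname{Im}V)G,\qquad Y=\sum_x\eta_x|\psi_x|^2 . \tag{6}$$

Let $J_l$ be the part of the last sum that comes from layers beyond $l$. Multiply (1) by $\psi^*$, sum over those layers and take the imaginary part. For $l\ge1$ this gives

$$J_l=\operatorname{Im}(\psi_l^*\psi_{l+1})\le\tfrac12Q_l,\qquad Q_l=\|\psi_l\|^2+\|\psi_{l+1}\|^2 . \tag{7}$$

The source acts as a boundary value: $\mathcal T_M(\psi_1,u)^T=(0,\psi_M)^T$. Since $\mathcal T_M$ is symplectic, $u=\mathcal A^T\psi_M$, where $\mathcal A$ is its upper left $N\times N$ block. The block $G_{M1}$ joining the end layers is therefore the inverse of $\mathcal A^T$, and

$$s_i(G_{M1})\ge 1/s_{N+1-i}(\mathcal T_M),\qquad i=1,\dots,N. \tag{8}$$

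**Reduction to one block.** For a point $c$ of the upper half-plane put

$$b(f)=\frac{f-c}{f-\bar c},$$

so that $|b|\le1$ when $Y\ge0$. Select a block of $n$ consecutive layers that does not contain layer $M$, and denote its site energies by $v$. Call the site energies to its left the past, and those to its right the future. With the past fixed and real, define

$$B(v)=\langle b(f)\rangle_{\rm future}. \tag{9}$$

**Lemma 1.** *Let $V_x$ have a density bounded by $\rho_{\max}$. Suppose that $\langle|B(v)|^2\rangle_v\ge\delta$ for every $M$, position of the block, past, unit vector $u$ and point $c$. Then*

$$\gamma_{\min}\ge\delta/(4n). \tag{10}$$

*Proof.* Take $M=Kn+1$ and real site energies, and divide the first $Kn$ layers into $K$ blocks. Almost surely $G$ exists, and $\psi_M\neq0$ by (8). By (6), the gradient of $f$ with respect to the last layer is then nonzero. Hence $f$ has a conditional density $p_j$ given the first $j$ blocks, for $0\le j\le K$.

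Let $x$ lie in the last layer. With the other site energies fixed, $f$ is a fractional linear function of $V_x$ with derivative $\psi_x^2$. It is either constant or one-to-one. Changing the variable from $V_x$ to $f$ gives $\langle p_K(f)\psi_x^2\rangle\le\rho_{\max}$. Summing over $x$ and applying Jensen's inequality, we get

$$\langle\ln\|\psi_M\|^2\rangle+\sum_{j=1}^K\Big\langle\ln\frac{p_j(f)}{p_{j-1}(f)}\Big\rangle+\langle\ln p_0(f)\rangle\le\ln(N\rho_{\max}). \tag{11}$$

The splitting is legitimate because each term has an integrable negative part. For the first term this follows from (8). The middle terms are relative entropies. The last term is treated next.

The relative entropy of $p_0$ with respect to the Cauchy density is nonnegative, so $\langle\ln p_0(f)\rangle\ge-\langle\ln\pi(1+f^2)\rangle$. Wegner's estimate [19] states that $\mathrm{Prob}(\|G\|>t)\le2\rho_{\max}NM/t$. Thus $\langle\ln p_0(f)\rangle\ge-O(\ln M)$, uniformly in $u$.

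Now fix the first $j-1$ blocks. Every atomless probability measure on the line has a conformal barycenter [20], that is, a point $c$ for which the mean of $b$ vanishes. Choose $c$ so that $\int b\,p_{j-1}=0$. Then $B=\int b\,(p_j-p_{j-1})$, and Pinsker's inequality gives

$$\int p_j\ln\frac{p_j}{p_{j-1}}\ge\frac12\Big(\int|p_j-p_{j-1}|\Big)^2\ge\frac12|B|^2 .$$

Each term of the sum in (11) is therefore at least $\delta/2$.

Finally, average over $u$ on the unit sphere. The mean of $\ln\|G_{M1}u\|$ is at least $\ln\|G_{M1}\|$ minus a constant that depends only on $N$. By (2) and (8), the first term of (11) is then at least $-2\gamma_{\min}M-o(M)$. Letting $K\to\infty$ proves (10). ∎

## 3. INVESTIGATION OF A SINGLE BLOCK

To use Lemma 1 we must show that averaging over the future does not wash out the dependence of $f$ on the block. We first show this for a weakly absorbing block, which screens the future, and then remove the absorption by analytic continuation.

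Fix $0<\sigma\le1$, $\Lambda\ge1$ and an integer $r\ge2$. Put

$$P=\frac{Nr\Lambda}{\sigma},\quad \mu=10+\ln P,\quad \delta_0=\frac1{400\mu P},\quad \eta=\frac{\sigma}{20\mu^2P},\quad q=1+\Big\lceil\frac{5\mu\Lambda}{\eta}\Big\rceil,\quad n=qr. \tag{12}$$

Since $q\eta\le6\mu\Lambda$ and $400\mu\le e^\mu$, these numbers satisfy

$$\eta nN/\sigma\le6\mu P,\qquad nN\le120\mu^3P^2,\qquad \delta_0\ge e^{10-2\mu}. \tag{13}$$

Divide the block into $q$ cells of $r$ layers. Let $S$ be a set of sites of the block, with indicator $1_S$. Take $v=a+\sigma\omega$, where $a$ is fixed and real, and the $\omega_x$ are independent standard Gaussians on $S$ and zero elsewhere.

We call $v$ *controlled* if the following holds in every cell. Each function $\phi$ on the cell that satisfies (1) in its layers $2,\dots,r-1$, with site energies $v+i\eta1_S$, obeys

$$\sum_{x\in\text{last two layers of the cell}}|\phi_x|^2\le\Lambda\sum_{x\in S\cap\text{cell}}|\phi_x|^2 . \tag{14}$$

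**Lemma 2.** *If $v$ is controlled with probability at least $1-\delta_0/8$, then $\langle|B(v)|^2\rangle_\omega\ge\delta_0/8$. This holds for any real past, any distribution of the real future, and any $u$ and $c$.*

The proof takes the next four steps.

**Complex shift.** Replace $v$ by $v+z1_S$ with $\operatorname{Im}z>0$. A null vector of $E-H$ must vanish on $S$, as one sees from the imaginary part of the quadratic form. It then solves (1) for any site energies on $S$, including controlled ones. By (14) it vanishes on two adjacent layers, and so it is zero.

Thus $G$ exists for all $\omega$, and $B(v+z1_S)$ is holomorphic in $z$ and bounded by 1. Moreover, $\det(E-H)$ is a nonzero polynomial in the site energies on $S$, so $G$ also exists at $z=0$ for almost every $\omega$. By dominated convergence,

$$w(y)=\langle|B(v+iy1_S)|^2\rangle_\omega$$

is continuous at $y=0$. We need a lower bound on $w(0)$.

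**Screening of the future.** Set $z=i\eta$ and let $v$ be controlled. Denote by $J^{(j)}$ the absorption sum beyond cell $j$, so that $J^{(0)}=Y$. Denote by $Q^{(j)}$ the left side of (14) for $\psi$ in cell $j$. By (7) and (14),

$$2J^{(j)}\le Q^{(j)}\le\frac\Lambda\eta\big(J^{(j-1)}-J^{(j)}\big).$$

Iteration gives $Q^{(q)}\le\tau Y$, where

$$\tau=\frac\Lambda\eta\Big(1+\frac{2\eta}\Lambda\Big)^{1-q}\le20\mu^2P^2e^{-5\mu}\le e^{-2\mu}.$$

Let $\tilde\psi,\tilde f,\tilde Y$ correspond to a second future, and let $l,l+1$ be the last two layers of the block. Green's formula on the layers $1,\dots,l$ reads

$$f-\tilde f=\tilde\psi_l^T\psi_{l+1}-\psi_l^T\tilde\psi_{l+1}.$$

Hence $|f-\tilde f|\le\tau(Y\tilde Y)^{1/2}$. Since $|f-\bar c|\ge2(Y\operatorname{Im}c)^{1/2}$,

$$|b(f)-b(\tilde f)|=\frac{2\operatorname{Im}c\;|f-\tilde f|}{|f-\bar c|\,|\tilde f-\bar c|}\le\frac\tau2 .$$

For two independent futures, $|B|^2=\langle|b(f)|^2\rangle-\frac12\langle|b(f)-b(\tilde f)|^2\rangle$. Average this over $\omega$, using $|b|\le1$ when $v$ is not controlled. With (13) we obtain

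$$w(\eta)\ge\langle|b(f)|^2\rangle-\frac{\tau^2}8-\frac{\delta_0}4\ge\langle|b(f)|^2\rangle-\frac{\delta_0}2 . \tag{15}$$

**Fluctuations in the absorbing block.** Keep $z=i\eta$ and fix the future, so that averages are over $\omega$ only. We show that $f$ cannot concentrate near any point $c$:

$$\langle|b(f)|^2\rangle\ge\frac1{50+56\,\eta|S|/\sigma}\ge\delta_0 . \tag{16}$$

The second inequality follows from (13).

To prove the first, write $\partial_x=\partial/\partial v_x$, with all site indices running over $S$. By (6),

$$\eta\sum_y|G_{xy}|^2=\operatorname{Im}G_{xx}, \tag{17}$$

so $|G_{xy}|\le1/\eta$. The resolvent identity relative to $\omega=0$ then shows that $\psi_x$ grows at most linearly in $\omega$. This justifies the integrations by parts below.

As a function of $v_x$, the element $G_{xx}$ is either zero or of the form $1/(\zeta-v_x)$ with $\operatorname{Im}\zeta<0$. Hence $\int\operatorname{Im}G_{xx}\,dv_x\le\pi$, and $\langle\operatorname{Im}G_{xx}\rangle\le\sqrt{\pi/2}\,/\sigma$.

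For $\nu>0$ introduce

$$X_x=\frac{\bar\psi_x^{\,2}}{|\psi_x|^2+\nu},\qquad D=\sum_x\Big(\frac{\omega_x}\sigma X_x-\partial_xX_x\Big).$$

Gaussian integration by parts gives the standard identities [21]

$$\langle bD\rangle=\sum_x\langle X_x\partial_xb\rangle,\qquad \langle|D|^2\rangle=\frac1{\sigma^2}\sum_x\langle|X_x|^2\rangle+\sum_{x,y}\big\langle\partial_yX_x\,\overline{\partial_xX_y}\big\rangle . \tag{18}$$

The moduli of $\partial X_x/\partial\psi_x$ and $\partial X_x/\partial\bar\psi_x$ add up to $2|\psi_x|/(|\psi_x|^2+\nu)$. By (6), therefore,

$$|\partial_yX_x|\le\frac{2|G_{xy}|\,|\psi_x|\,|\psi_y|}{|\psi_x|^2+\nu},\qquad |\partial_yX_x|\,|\partial_xX_y|\le4|G_{xy}|^2 .$$

The ratios of amplitudes, which could be large, have cancelled in the product. Using (17) and $\eta\le\sigma$, we find, uniformly in $\nu$,

$$\langle|D|^2\rangle\le\frac{|S|}{\sigma^2}+\frac{4\sqrt{\pi/2}\,|S|}{\sigma\eta}\le\frac{7|S|}{\sigma\eta}. \tag{19}$$

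As $\nu\to0$, the sum $\sum_xX_x\partial_xb$ tends to $b'(f)\sum_x|\psi_x|^2=\chi/(2i\eta)$, where

$$\chi=2i\,Yb'(f)=(1-|b|^2)\frac{1-b}{1-\bar b}.$$

The convergence is dominated, because $|\chi|\le1$. Also,

$$|\chi-1|\le|b|^2+2|b|(1+|b|)\le5|b| .$$

Put $\|b\|_2=\langle|b|^2\rangle^{1/2}$. Then (18), (19) and the Cauchy–Schwarz inequality give

$$1-5\|b\|_2\le|\langle\chi\rangle|\le\|b\|_2\sqrt{28\,\eta|S|/\sigma},$$

which implies (16). Together with (15) and (13), this yields

$$w(\eta)\ge\delta_0/2\ge e^{-2\mu}. \tag{20}$$

**Return to real site energies.** Decompose $\sigma\omega=\sigma\omega^\perp+t1_S$, with $\omega^\perp$ orthogonal to $1_S$. The variable $t$ is Gaussian with variance $\kappa^{-2}=\sigma^2/|S|$ and is independent of $\omega^\perp$. Define

$$\Phi(z)=B(a+\sigma\omega^\perp+z1_S)\,e^{-\kappa^2z^2/4}.$$

Then

$$w(y)\,e^{\kappa^2y^2/2}=\frac\kappa{\sqrt{2\pi}}\Big\langle\int|\Phi(t+iy)|^2dt\Big\rangle_{\omega^\perp}. \tag{21}$$

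The function $\Phi$ is holomorphic and decreases rapidly in each horizontal strip of the upper half-plane. By a contour shift and Plancherel's theorem, the integral in (21) has the form $\int e^{-2py}|\hat\Phi(p)|^2dp$, with $\hat\Phi$ independent of $y$. By Hölder's inequality, the logarithm of (21) is convex for $y>0$, and by continuity also down to $y=0$.

Apply convexity at the points $0,\eta,\eta/\theta$, where $0<\theta<1$, and use $w\le1$:

$$\ln\frac1{w(0)}\le\frac1{1-\theta}\ln\frac1{w(\eta)}+\frac{\kappa^2\eta^2}{2\theta}.$$

By (12) and (13), $\kappa^2\eta^2\le0.3/\mu$. Take $\theta=1/(4\mu)$. In view of (20),

$$\ln\frac{w(\eta)}{w(0)}\le\frac{2\mu}{4\mu-1}+0.6<\ln4 .$$

Hence $w(0)\ge\delta_0/8$, and Lemma 2 is proved. ∎

**Gaussian component.** Let $S$ be the whole block, and take $a=U$, $r=2$, $\Lambda=1$. Condition (14) is then an identity, and $P=2N/\sigma$. After averaging over $U$, Lemma 2 shows that Lemma 1 applies with $\delta=\delta_0/8$. By (13),

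$$\gamma_{\min}\ge\frac{\delta_0}{32n}\ge\frac{N}{1\,536\,000\,\mu^4P^3}.$$

This implies (4). ∎

**Rectangular and other distributions.** We extract a narrow Gaussian component at most sites, and check that the remaining sites do not spoil (14). It suffices to treat $\varepsilon\le1$. Put

$$\alpha=\varepsilon/10,\quad h=N^{-\alpha},\quad \sigma=h^2,\quad \Lambda=N^\alpha,\quad R=\lceil4/\alpha\rceil,\quad r=2R .$$

Then $P=2RN^{1+3\alpha}$, and (13) gives $nN\le N^3$ for large $N$.

Let $\rho_h(a)=\inf_{|t-a|<h}\rho(t)$. Let $\varphi$ be the centered Gaussian density of width $\sigma$, conditioned on $|t|<h$. If $\mathcal V$ is the total variation of $\rho$, then

$$\rho_h*\varphi\le\rho,\qquad \int\rho_h\ge1-2h\mathcal V .$$

The site energies can therefore be sampled independently as follows.

- With probability $\int\rho_h$, the site belongs to $S$ and $v_x=a_x+t_x$. Here $a_x$ has density proportional to $\rho_h$, and $t_x$ is independent of it with density $\varphi$.
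- Otherwise $v_x=a_x$, with density proportional to $\rho-\rho_h*\varphi$.

The $t_x$ can be coupled to untruncated Gaussians $\sigma\omega_x$ so that they agree throughout $S$, except with probability at most $2nN\exp(-N^{2\alpha}/2)$.

Equation (1) expresses the value at a site $x$ through at most $2d$ *parents*. These are the preceding site along the bar, the transverse neighbors of that site, and the site two steps back. Call the pair $(S,a)$ good if two conditions hold:

1. The block contains no chain of $R$ sites outside $S$ in which each site is a parent of the previous one.
2. $|a_x|\le A=N^{\alpha/(4R)}$ throughout the block.

The first condition fails with probability at most $nN(4dh\mathcal V)^R=O(1/N)$. The second fails with probability at most $nN\,\mathrm{Prob}(|V_x|>A-1)$, which tends to zero because all moments are finite. So $(S,a)$ is good with probability at least $1/2$ for large $N$.

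Suppose that $(S,a)$ is good and that all $\sigma|\omega_x|\le1$. Start at a site in the last two layers of a cell. Whenever a value $\phi_x$ with $x\notin S$ occurs, replace it by its expression through the parents. Every branch reaches $S$ after at most $R-1$ substitutions, and so stays inside the cell.

In each substitution, the moduli of the coefficients add up to at most $A_1=E_0+A+2d+1$. A given site of $S$ is reached from at most $(2d+1)^R$ starting sites. Hence (14) holds with the constant

$$(2d+1)^RA_1^{2R}=O(N^{\alpha/2}),$$

which is less than $\Lambda$ for large $N$. The probability that some $\sigma|\omega_x|$ exceeds 1 is at most $2nN\exp(-N^{4\alpha}/2)$, far below $\delta_0/8$.

Lemma 2 thus applies to every good pair. For the original distribution and large $N$,

$$\langle|B(v)|^2\rangle\ge\frac{\delta_0}{16}-2nNe^{-N^{2\alpha}/2}\ge\frac{\delta_0}{32}.$$

A density of bounded variation is bounded, so Lemma 1 and (13) give

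$$\gamma_{\min}\ge\mathrm{const}\cdot\frac{N}{\mu^4P^3}\ge N^{-2-10\alpha}$$

for large $N$. This is (3). ∎

**Cauchy component.** Here the passage between real and absorbing layers is exact, and a block of two layers is enough. Take $M=2K+1$ and fix $U$. For $0\le j\le K$, let system $j$ be the bar in which $\lambda C_x$ is replaced by $i\lambda$ in all layers beyond $2j$. The last layer always absorbs, so a null vector of $E-H$ would vanish there and hence everywhere. Thus $G$ exists.

Let $u$ now be a real $N\times k$ matrix of rank $k$, and let $F_j=u^TGu$ in system $j$. The matrix $Y_j=\operatorname{Im}F_j$ is real and symmetric. It is positive definite by (6) and (8).

Fix the real site energies of system $j$. At the $2N$ sites of layers $2j+1$ and $2j+2$, put

$$V_x=U_x+i\lambda\frac{1+\zeta_x}{1-\zeta_x},\qquad|\zeta_x|\le1 .$$

At $\zeta=0$ this is system $j$. If the $\zeta_x$ are independent and uniform on the unit circle, it is system $j+1$. Define the matrices

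$$\hat F(\zeta)=Y_j^{-1/2}\big(u^TGu-\operatorname{Re}F_j\big)Y_j^{-1/2},\qquad \hat b=(\hat F-i)(\hat F+i)^{-1}.$$

Then $\hat b$ is holomorphic in the polydisc, $\|\hat b\|\le1$ and $\hat b(0)=0$. From

$$\operatorname{Im}\hat F=(1-\hat b^*)^{-1}(1-\hat b^*\hat b)(1-\hat b)^{-1}$$

we obtain

$$\ln\det Y_{j+1}-\ln\det Y_j=\ln\det(1-\hat b^*\hat b)-2\ln|\det(1-\hat b)| . \tag{22}$$

The function $\det(1-\hat b)$ is holomorphic, bounded by $2^k$, and equal to 1 at the origin. By subharmonicity, the mean of $\ln|\det(1-\hat b)|$ over the torus is nonnegative. It also follows that the positive part of (22) has mean at most $2k\ln2$, so these increments can be averaged and summed. The first term on the right of (22) is at most $-\operatorname{tr}\hat b^*\hat b$.

Let $\Psi_x$ be row $x$ of $GuY_j^{-1/2}$ in system $j$. By (6),

$$\frac{\partial\hat b}{\partial\zeta_x}(0)=\lambda\Psi_x^T\Psi_x .$$

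This matrix has Hilbert–Schmidt norm $m_x=\lambda\|\Psi_x\|^2$. Parseval's identity gives $\langle\operatorname{tr}\hat b^*\hat b\rangle\ge\sum m_x^2$, where the sum runs over the two layers.

By (6), the $m_x$ add up to $k$ over all absorbing sites. Inequality (7), applied to each column, gives $2\lambda J_{2j+2}\le J_{2j}-J_{2j+2}$. So the two layers absorb at least the fraction $2\lambda/(1+2\lambda)$ of the total. By the Cauchy–Schwarz inequality, the mean of (22) is at most $-\Delta$, where

$$\Delta=\frac1{2N}\Big(\frac{2\lambda k}{1+2\lambda}\Big)^2 .$$

Since $\|Y_0\|\le\|u\|^2/\lambda$, summation over $j$ gives

$$\langle\ln\det Y_K\rangle\le k\ln(\|u\|^2/\lambda)-K\Delta . \tag{23}$$

In system $K$ only the last layer absorbs. Hence $Y_K=\lambda u^TG_{M1}^*G_{M1}u$, and the matrix $\lambda G_{M1}^*G_{M1}=\operatorname{Im}G_{11}$ is real. Let the columns of $O$ be orthonormal real eigenvectors for its $k$ largest eigenvalues. Then

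$$\det Y_K\ge\lambda^k\det(O^Tu)^2\prod_{i\le k}s_i(G_{M1})^2 .$$

Average over $U$ and over matrices $u$ with independent standard Gaussian entries. The mean of $\ln\det(O^Tu)^2$ is a finite constant. Use (8) together with $s_i(\mathcal T_M)\le\|T_M\|\,s_i(\mathcal T_{2K})$, noting that $\mathcal T_{2K}$ contains only the original real site energies. By (2), the left side of (23) is then at least

$$-4K\sum_{i\le k}\gamma_{N+1-i}-o(K).$$

Letting $K\to\infty$ gives $\sum_{i\le k}\gamma_{N+1-i}\ge\Delta/4$, which is (5). ∎

## 4. COMPARISON WITH EARLIER RESULTS AND DISCUSSION

### 4.1. Restrictions on the Scaling Parameter

The table lists the resulting upper bounds on $g=1/(\gamma_{\min}L)$. They hold for any fixed strength of disorder and for large $L$.

| Distribution of $V_x$ | Any $d\ge2$ | $d=2$ | $d=3$ |
|---|---|---|---|
| Rectangular | $L^{2d-3+\varepsilon}$ | $L^{1+\varepsilon}$ | $L^{3+\varepsilon}$ |
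| Gaussian component | $\mathrm{const}\cdot L^{2d-3}\ln^4L$ | $\mathrm{const}\cdot L\ln^4L$ | $\mathrm{const}\cdot L^3\ln^4L$ |
| Cauchy component | $2(2+1/\lambda)^2L^{d-2}$ | $2(2+1/\lambda)^2$ | $2(2+1/\lambda)^2L$ |

The first two rows concern the models discussed in [1]. For $d=2$ they replace the exponential bound of [8] by a power, although [8] allows an arbitrary bounded density. They apply on both sides of $W_c$. In particular, they cover the proposed band of critical states, where $\beta_{\min}$ stays finite and the information on $\gamma_{\min}$ in [1] is numerical.

If one accepts the inequality $\beta_{\min}\ge2\gamma_{\min}$ of [1], then for $W<W_c$, $E=0$ and large odd $L$ the true exponent lies between two powers:

$$N^{-2-\varepsilon}\le\gamma_{\min}\le\mathrm{const}/N .$$

We have neither used nor verified that inequality.

The last row has exactly the power $L^{d-2}$ proposed in [1] for the metal. It holds for models in which the second moments are infinite. For $d=2$ it shows that $g$ is bounded, so these models have no metallic phase in the sense of finite-size scaling.

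For $k=N$, the first inequality in (5) has the correct order in $N$ for the Anderson model. Indeed, Hadamard's inequality gives

$$\sum_i\gamma_i\le\tfrac12\langle\ln\det(1+T_1^TT_1)\rangle\le\mathrm{const}\cdot N .$$

### 4.2. What Remains Open

The power 2 in Theorem 1 is not expected to be optimal. Up to factors $N^\varepsilon$, each block is shown to supply information of order $1/N$. It must also be about $N$ layers long, so that the imaginary shift can be removed. With a Cauchy component the second requirement disappears, which accounts for the difference between the two theorems.

All our bounds on $\gamma_{\min}$ are lower bounds. They do not prove that a metallic phase exists, and they do not decide whether the critical point splits into a band. Purely discrete distributions are not covered.

## 5. CONCLUSIONS

The localization length of an Anderson bar grows at most as a power of its cross section. For the rectangular and Gaussian distributions it does not exceed $N^{2+\varepsilon}$, and in the presence of a Cauchy component it does not exceed $\mathrm{const}\cdot N$. These statements refer to the true Lyapunov exponent and need no assumption relating it to moments of the solution. The remaining step toward the law of [1] is to lower the power $2+\varepsilon$ to 1 for distributions of finite variance, and to prove a matching bound in the opposite direction at weak disorder.
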